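\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainagain}{Theorem \ref{main}}
\newtheorem*{linearagain}{Theorem \ref{linear}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\title[Complements with Rank Less Than Genus]{Hyperbolic Knot and Handlebody Complements with Rank Less Than Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are hyperbolic knots in $S^3$ for which the rank of the knot group is smaller than the Heegaard genus of the exterior. This answers a question of Tao Li. More generally, every compact orientable 3-manifold without spherical boundary contains handlebodies of every positive genus whose exteriors are hyperbolic and have Heegaard genus exceeding rank by as much as we like. We then show that for knots in $S^3$ the difference can grow linearly with the rank.
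\end{abstract}

\maketitle

\section{Introduction}

The rank $r(N)$ of a compact orientable 3-manifold $N$ is the least number of elements that generate $\pi_1(N)$. Its Heegaard genus $g(N)$ is the least genus of a closed surface that splits $N$ into two compression bodies. When $\partial N$ is empty or connected, one of these is a handlebody carrying $\pi_1(N)$, so $r(N)\le g(N)$. For the exterior $E(K)$ of a knot $K\subset S^3$, the genus is one more than the tunnel number of $K$.

In \cite{Waldhausen}, Waldhausen asked whether rank and genus always agree. Boileau and Zieschang \cite{BZ} found closed Seifert fibered spaces of rank 2 and genus 3. The difference was shown to be unbounded for graph manifolds by Schultens and Weidmann \cite{SW}, and for closed hyperbolic manifolds by Li \cite{LiRank}. At the end of that paper, Li asked whether there is a knot in $S^3$ with $r(E(K))<g(E(K))$, and whether there is a prime one. We know of no earlier example of either kind.

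Myers \cite{Myers} showed how to find a knot with hyperbolic exterior in any compact orientable 3-manifold, by inserting copies of one fixed tangle throughout a handle decomposition. Adams, Gomez-Paz, Kang, Krause, Li, Marple and Tan \cite{AGKKLMT} used a second tangle to obtain handlebodies of any genus. As they do, we call a manifold tg-hyperbolic if, once its torus boundaries are removed, it has a complete finite-volume hyperbolic metric with totally geodesic boundary.

In this paper, we insert copies of a fixed tangle along the curves of a Heegaard diagram, and obtain the following:

\begin{theorem}\label{main}
Let $M$ be a compact connected orientable 3-manifold with no spherical boundary components, and let $h,n\ge 1$. Then the interior of $M$ contains a genus $h$ handlebody whose exterior $E$ is tg-hyperbolic and satisfies $g(E)\ge r(E)+n$.
\end{theorem}

Hyperbolic knots are prime, so the case $M=S^3$, $h=1$ answers both parts of Li's question. In that case we can also control the size of the rank.

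\begin{theorem}\label{linear}
There is a constant $C$ such that for every $n\ge1$ there is a hyperbolic knot $K\subset S^3$ with
\[
r(E(K))\le Cn \qquad\text{and}\qquad g(E(K))\ge r(E(K))+n .
\]
\end{theorem}

Dehn surgery then gives closed examples with trivial first homology:

\begin{corollary}\label{spheres}
For every $n\ge1$ there is a hyperbolic integer homology sphere $\Sigma$, obtained by surgery on a knot in $S^3$, with $g(\Sigma)\ge r(\Sigma)+n$.
\end{corollary}

The strategy is to transfer the difference between genus and rank from a closed manifold $M_0$ to a submanifold of $S^3$. We draw a Heegaard diagram of $M_0$ on an unknotted handlebody $U\subset S^3$ and take several parallel copies of each curve. Along each copy we drill a knotted arc out of $U$. The resulting manifold $Y$ is a handlebody exterior. Adding suitable 2-handles to $Y$ produces the connected sum of $M_0$ with one trefoil exterior for each arc, so each arc contributes two to a lower bound for the genus. Each arc also costs two generators, but the subgroup they generate contains a relator of $\pi_1(M_0)$, and we are free to conjugate them. With enough arcs, these conjugates of relators and lifts of generators of $\pi_1(M_0)$ generate all of $\pi_1(U)$. Thus $g(Y)-r(Y)\ge g(M_0)-r(M_0)$.

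To finish, we put a knot or handlebody with simple exterior in the complement of $Y$, and move it by a high power of a pseudo-Anosov map. Twisting by a map that extends over a handlebody, so that the ambient manifold is unchanged, is a device of Minsky, Moriah and Schleimer \cite{MMS}. The plan of first building a manifold with boundary from annulus sums, and then preserving its genus under a complicated gluing, follows Li \cite{LiRank}. We rely on his theorem on such gluings \cite{LiAmalg}. The new step is the transfer from $M_0$ to $Y$.

In Section \ref{prelim}, we collect the results we quote and describe the tangle. In Section \ref{calc}, we construct $Y$ and estimate its rank and genus. Theorem \ref{main} is proved in Section \ref{proofmain}. In Section \ref{bounds}, which does not depend on Section \ref{proofmain}, we prove Theorem \ref{linear} and Corollary \ref{spheres} using knots that lie on $\partial Y$.

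\section{Preliminaries}\label{prelim}

All 3-manifolds are compact, connected and orientable. A curve is a simple closed curve, and intersection numbers are geometric.

\begin{definition}
A \emph{compressing curve} of $N$ is an essential curve in $\partial N$ that bounds a disk in $N$. We call $N$ \emph{boundary-irreducible} if it has no compressing curve, and \emph{atoroidal} if $\pi_1(N)$ has no subgroup isomorphic to $\mathbb Z^2$. A properly embedded annulus or torus is \emph{essential} if it is incompressible and not boundary-parallel. An irreducible, boundary-irreducible manifold without essential annuli or tori is \emph{simple}.
\end{definition}

\begin{theorem}[Thurston \cite{Thurston}]\label{thurston}
A 3-manifold whose boundary is nonempty and contains no sphere is tg-hyperbolic if and only if it is simple.
\end{theorem}

\begin{theorem}[\cite{Myers} for $h=1$, \cite{AGKKLMT} for $h\ge2$]\label{existence}
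Let $W$ be a 3-manifold with no spherical boundary components and let $h\ge1$. Then the interior of $W$ contains a genus $h$ handlebody with simple exterior.
\end{theorem}

In defining $g(N)$, we allow the components of $\partial N$ to be divided between the two compression bodies in any way. Requiring them all to lie on one side can only increase the genus, so Theorem \ref{main} holds with that convention too. We use two standard facts about manifolds without spherical boundary components.

\begin{lemma}\label{genusfacts}\leavevmode
\begin{enumerate}
\item If $\partial N$ is connected and $N'$ is obtained from $N$ by attaching 2-handles and 3-handles, then $g(N')\le g(N)$.
\item $g(N_1\# N_2)=g(N_1)+g(N_2)$.
\end{enumerate}
\end{lemma}

The first holds because the new handles can be added to the compression body that contains $\partial N$. The second follows from Haken's lemma \cite{Haken}; see \cite{CG} for manifolds with boundary. Our only source of a difference between rank and genus is the next theorem.

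\begin{theorem}[Boileau--Zieschang \cite{BZ}]\label{bz}
There is a closed irreducible Seifert fibered space $B$ with $r(B)=2$ and $g(B)=3$.
\end{theorem}

For a closed surface $F$ of genus at least 2, let $d$ denote distance in the curve complex of $F$. Two curves that meet at most twice cannot fill $F$, since $\chi(F)\le-2$. Hence curves at distance at least 3 meet at least three times.

\begin{lemma}\label{curves}
Let $N$ be irreducible, with connected boundary $F$ of genus at least 2.
\begin{enumerate}
\item Some nonseparating curve in $F$ has distance at least 3 from every compressing curve of $N$.
\item If $N$ is a handlebody, it has an orientation-preserving homeomorphism $\Psi$ whose restriction $\psi$ to $F$ satisfies $d(\delta,\psi^m(\gamma))\to\infty$ as $m\to\infty$, for all essential curves $\gamma$ and $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are Heegaard splittings of arbitrarily large distance in each genus at least 2 \cite{Hempel}. So if $N$ is a handlebody, some curve has distance at least 4 from all compressing curves, and we take a nonseparating curve disjoint from it. In general, every compressing curve of $N$ bounds a disk in the characteristic compression body of $F$ \cite{Bonahon}. Filling the other boundary components of this compression body with handlebodies gives a handlebody, which reduces us to the first case.

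(2) Some pseudo-Anosov map of $F$ extends over $N$ \cite{FL}, and pseudo-Anosov maps have positive translation length on the curve complex \cite{MM}.
\end{proof}

\begin{theorem}[Li \cite{LiAmalg}]\label{li}
Let $N_1$ and $N_2$ be irreducible, boundary-irreducible 3-manifolds, neither of which is an $I$-bundle over a closed surface. For $i=1,2$, let $F_i$ be a component of $\partial N_i$ of genus $f\ge2$, and let $\delta_i\subset F_i$ be an essential curve. There is a number $D$ such that every gluing map $\phi:F_2\to F_1$ with $d(\delta_1,\phi(\delta_2))\ge D$ satisfies
\[
g(N_1\cup_\phi N_2)=g(N_1)+g(N_2)-f .
\]
\end{theorem}

\begin{remark}
Li measures the distance between boundary curves of fixed essential surfaces in $N_1$ and $N_2$. Using $\delta_1$ and $\delta_2$ instead changes $D$ by a constant. He records the formula when each $\partial N_i$ is connected, which is the only case needed in Section \ref{bounds}. His main theorem allows further incompressible boundary components. Under our hypotheses, it says that the gluing surface is isotopic to a thin surface in an untelescoping of a minimal genus splitting. That splitting is then an amalgamation of splittings of $N_1$ and $N_2$, which gives the same formula.
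\end{remark}

We also need a case of the gluing lemma of Myers \cite[Lemma 3.3]{Myers}, which is recalled in \cite[Section 2]{AGKKLMT}.

\begin{definition}
Let $P$ be a compact surface in $\partial N$. The pair $(N,P)$ has \emph{Property C$'$} if:
\begin{enumerate}
\item $N$ is irreducible, and both $P$ and $\overline{\partial N-P}$ are incompressible;
\item no component of $P$ is a sphere, disk, annulus or torus;
\item every properly embedded disk that meets $P$ in one arc or two disjoint arcs is boundary-parallel;
\item every properly embedded incompressible annulus that misses $\partial P$, and every incompressible torus, is boundary-parallel.
\end{enumerate}
\end{definition}

\begin{lemma}[Gluing Lemma]\label{gluing}
Suppose $N=N_1\cup N_2$, where $P=N_1\cap N_2=\partial N_1\cap\partial N_2$ is a compact surface. If $(N_1,P)$ and $(N_2,P)$ have Property C$'$, then $N$ is simple.
\end{lemma}

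Given curves $c_i\subset\partial N_i$ for $i=1,2$, an \emph{annulus sum} of $N_1$ and $N_2$ along these curves is formed by identifying an annular neighborhood of $c_1$ with one of $c_2$.

\begin{lemma}\label{annulussum}
Let $N$ be an annulus sum of irreducible manifolds $N_1$ and $N_2$ along curves $c_i$ that are not null-homotopic in $N_i$. Then $N$ is irreducible and $\pi_1(N)=\pi_1(N_1)*_{\mathbb Z}\pi_1(N_2)$. If, for $i=1,2$, every compressing curve of $N_i$ meets $c_i$ at least twice, then $N$ is boundary-irreducible.
\end{lemma}

\begin{proof}
The gluing annulus $A$ is incompressible on both sides, which gives the first assertion. For the second, suppose $\partial N$ has a compressing disk, and choose one, $\Delta$, that meets $A$ in as few components as possible. There are no circles of intersection, since $A$ is incompressible. If some arc of intersection were inessential in $A$, we could surger $\Delta$ along an outermost disk of $A$. This gives two disks with fewer intersections, one of which is still a compressing disk. So every arc spans $A$.

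If there is such an arc, an outermost subdisk of $\Delta$ lies in some $N_i$ and its boundary crosses $c_i$ exactly once, contrary to hypothesis. So $\Delta$ lies in some $N_i$ and misses $A$. By hypothesis, $\partial\Delta$ bounds a disk in $\partial N_i$. That disk cannot contain $c_i$, so it lies in $\partial N$, a contradiction.
\end{proof}

We now describe the tangle that we will insert.

\begin{construction}\label{theta}
Put a trefoil $T\subset S^3$ in 4-plat position, with its two maxima side by side at the same height. Join the maxima by a horizontal segment $\tau$. The endpoints of $\tau$ divide $T$ into arcs $e_1$ and $e_2$, each containing one minimum. Let $V$ be the exterior of the theta graph $T\cup\tau$. Let $\sigma$ and $\mu$ be disjoint curves on $\partial V$ that are meridians of the edges $\tau$ and $e_2$, respectively. Write $Q$ for the exterior of $T$, and recall that $g(Q)=2$.

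For a 3-manifold $N$ and a curve $c\subset\partial N$, let $N[c]$ denote an annulus sum of $N$ and $V$ along $c$ and $\sigma$. For disjoint curves $c_1,\dots,c_k$, which may be parallel, we define $N[c_1,\dots,c_k]$ by attaching a separate copy $V_j$ of $V$ along each $c_j$.
\end{construction}

\begin{lemma}\label{V}
The manifold $V$ is a genus two handlebody, and the following hold.
\begin{enumerate}
\item Attaching a 2-handle to $V$ along $\sigma$ gives $Q$.
\item Attaching a 2-handle to $V$ along $\mu$ gives a solid torus with longitude $\sigma$.
\item The class of $\sigma$ in $\pi_1(V)$ is nontrivial and is not a proper power.
\item Every compressing curve of $V$ meets $\sigma$ at least twice.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a level sphere just below the maxima. The part of $T\cup\tau$ above it is an unknotted tree, whose exterior in the upper ball is a collar of a four-holed sphere. So $V$ is homeomorphic to the exterior of the trivial 2-string tangle in the lower ball, which is a genus two handlebody.

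Attaching a 2-handle along the meridian of an edge erases that edge from the graph. This proves (1). It also proves (2), since the knot $\tau\cup e_1$ has only one minimum and is therefore trivial, and $\sigma$ is its meridian.

By (1), $H_1(V)/\langle\sigma\rangle\cong\mathbb Z$. So $\sigma$ is primitive in $H_1(V)\cong\mathbb Z^2$, which proves (3). If a compressing curve meets $\sigma$ once, then $\sigma$ belongs to a free basis of $\pi_1(V)$. If a compressing curve misses $\sigma$, then $\sigma$ is conjugate into a cyclic free factor, and by (3) it again belongs to a free basis. In either case $\pi_1(Q)$ would be cyclic. This proves (4).
\end{proof}

\section{Rank and Genus Calculations}\label{calc}

There are two useful ways to add 2-handles to $N[c]$. The first recovers $N$, and the second kills $c$. We write $N(c_1,\dots,c_k)$ for the result of attaching 2-handles to $N$ along $c_1,\dots,c_k$.

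\begin{lemma}\label{undo}
Let $N$ be homeomorphic to the exterior of a handlebody of genus $f\geq 1$ in $S^3$, and let $c\subset\partial N$ be a curve. Then $N[c]$ is homeomorphic to the exterior of a handlebody of genus $f+1$ in $S^3$. Moreover,
\[
g(N[c])\ge g(N)\qquad\text{and}\qquad r(N[c])\le r(N)+2 .
\]
\end{lemma}

\begin{proof}
Attach a 2-handle to $N[c]$ along $\mu$. By Lemma \ref{V}(2), the result is $N$ with a solid torus glued on along a longitudinal annulus, and this is homeomorphic to $N$. Hence $N[c]$ is the exterior of a properly embedded arc in $N$, namely the cocore of the 2-handle. Drilling out this arc adds a 1-handle to the complementary handlebody. The genus inequality follows from Lemma \ref{genusfacts}(1), and the rank inequality from van Kampen's theorem.
\end{proof}

\begin{lemma}\label{kill}
The connected sum of $N(c_1,\dots,c_k)$ with $k$ copies of $Q$ can be obtained from $N[c_1,\dots,c_k]$ by attaching 2-handles.
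\end{lemma}

\begin{proof}
Let $A_j=N\cap V_j$, and attach a 2-handle along each of the two components of each $\partial A_j$. The annulus $A_j$ and the cores of its two 2-handles form a separating sphere $S_j$. Cut along all the $S_j$ and cap off the new boundary spheres with balls.

The piece containing $V_j$ consists of $V_j$, two 2-handles attached along parallel copies of $\sigma$, and a ball filling the space between them. The two handles and the ball together form a single 2-handle attached along $\sigma$. So this piece is $Q$, by Lemma \ref{V}(1). For the same reason, the piece containing $N$ is $N(c_1,\dots,c_k)$.
\end{proof}

\begin{definition}
Let $M_0$ be a closed 3-manifold. A \emph{$\rho$-generated diagram} of $M_0$ consists of a handlebody $U$ and disjoint curves $c_1,\dots,c_k\subset\partial U$ such that:
\begin{enumerate}
\item $U(c_1,\dots,c_k)$ is $M_0$ with some open balls removed;
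\item $\pi_1(U)$ is generated by $\rho$ elements together with one element from the conjugacy class of each $c_j$.
\end{enumerate}
\end{definition}

Condition (2) asks for generation, and not merely normal generation. This is why we allow parallel curves.

\begin{lemma}\label{diagram}
Let $M_0=U\cup U'$ be a Heegaard splitting of genus $p$. Let $d_1,\dots,d_p$ bound disjoint disks that cut $U'$ into a ball. Then $M_0$ has an $r(M_0)$-generated diagram on $U$ in which each curve is parallel to some $d_i$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_p$ be a free basis of $\pi_1(U)$. Put $\rho=r(M_0)$, and choose $y_1,\dots,y_\rho\in\pi_1(U)$ whose images generate $\pi_1(M_0)$. The kernel of $\pi_1(U)\to\pi_1(M_0)$ is the normal closure of the $d_i$. So each $x_l$ is the product of a word in the $y$'s and finitely many conjugates of the $d_i^{\pm1}$. List the conjugates of the $d_i$ that occur in these $p$ expressions, and lengthen the list if necessary so that every $d_i$ is represented. For each entry, take a separate parallel copy of the corresponding curve $d_i$.

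Condition (2) holds by construction. The chosen curves bound disjoint disks that cut $U'$ into balls, which gives condition (1).
\end{proof}

\begin{proposition}\label{transfer}
Let $(U;c_1,\dots,c_k)$ be a $\rho$-generated diagram of $M_0$, where $U$ has positive genus, and let $Y=U[c_1,\dots,c_k]$. Then $Y$ is homeomorphic to the exterior of a handlebody in $S^3$, and
\[
r(Y)\le\rho+2k,\qquad g(Y)\ge g(M_0)+2k .
\]
\end{proposition}

\begin{proof}
The handlebody $U$ is the exterior of an unknotted handlebody in $S^3$, so the first claim follows by applying Lemma \ref{undo} $k$ times. In particular, $\partial Y$ is connected.

By Lemma \ref{kill}, we can attach 2-handles and 3-handles to $Y$ to obtain the connected sum of $M_0$ and $k$ copies of $Q$. Lemma \ref{genusfacts} gives
\[
g(Y)\ge g(M_0)+k\,g(Q)=g(M_0)+2k .
\]

For the rank, choose a basepoint in $U$ and a path in $U$ from it to each $c_j$. Using these paths, regard $c_j$ as an element of $\pi_1(U)$, and regard a free basis $a_j,b_j$ of $\pi_1(V_j)$ as a pair of elements of $\pi_1(Y)$. Then $\pi_1(Y)$ is generated by the image of $\pi_1(U)$ and all the $a_j,b_j$. Since $c_j$ is identified with the curve $\sigma$ in $V_j$, its image is a word in $a_j$ and $b_j$.

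Choose $y_1,\dots,y_\rho$ and $w_1,\dots,w_k$ in $\pi_1(U)$ so that the $y_i$ and the $w_jc_jw_j^{-1}$ generate $\pi_1(U)$. We use the same letters for their images in $\pi_1(Y)$. Let $G\le\pi_1(Y)$ be generated by the $\rho+2k$ elements
\[
y_1,\dots,y_\rho,\qquad w_ja_jw_j^{-1},\quad w_jb_jw_j^{-1}\quad(1\le j\le k).
\]
Then $G$ contains every $w_jc_jw_j^{-1}$, so it contains the image of $\pi_1(U)$. In particular it contains every $w_j$, and hence every $a_j$ and $b_j$. Thus $G=\pi_1(Y)$.
\end{proof}

Next we check that the construction creates no tori, even though $M_0$ may contain some.

\begin{lemma}\label{atoroidal}
If $N$ is irreducible and atoroidal, and $c\subset\partial N$ is not null-homotopic in $N$, then $N[c]$ is irreducible and atoroidal, and $\pi_1(N)$ injects into $\pi_1(N[c])$.
\end{lemma}

\begin{proof}
By Lemmas \ref{annulussum} and \ref{V}(3), $N[c]$ is irreducible and its fundamental group is $\pi_1(N)*_{\langle\sigma\rangle}\pi_1(V)$. Since $\sigma$ is not a proper power, $\langle\sigma\rangle$ is malnormal in the free group $\pi_1(V)$. So in the Bass--Serre tree, two distinct edges at a vertex of type $V$ have stabilizers that intersect trivially. Every line in the tree passes through such a vertex, so no nontrivial element fixes a line pointwise.

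A subgroup isomorphic to $\mathbb Z^2$ either fixes a vertex or acts by translations on a line. The first is impossible because neither vertex group contains $\mathbb Z^2$. The second is impossible because the action on the line would have nontrivial kernel.
\end{proof}

\begin{proposition}\label{Yn}
There is a constant $C_0$ such that for every $n\ge1$ there is a decomposition $S^3=Y_n\cup_F H$ along a closed connected surface $F$ of genus at least 2, where:
\begin{enumerate}
\item $H$ is a handlebody;
\item $Y_n$ is irreducible, boundary-irreducible and atoroidal, and is not an $I$-bundle over a closed surface;
\item $r(Y_n)\le C_0n$ and $g(Y_n)\ge r(Y_n)+n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{diagram} to a genus 3 splitting of the manifold $B$ in Theorem \ref{bz}. We obtain a 2-generated diagram of $B$. Let $k$ be its number of curves. None of the curves is null-homotopic in the handlebody of the diagram. Otherwise, by Dehn's lemma, a nonseparating curve $d_i$ would bound disks on both sides of the splitting, and $B$ would contain a nonseparating sphere.

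Take the boundary connected sum of $n+2$ copies of this diagram, along disks that miss the curves. This is a $2(n+2)$-generated diagram, with $k(n+2)$ curves, of the connected sum of $n+2$ copies of $B$. That connected sum has genus $3(n+2)$. Proposition \ref{transfer} gives a handlebody exterior $Y'$ with
\[
r(Y')\le(2k+2)(n+2),\qquad g(Y')\ge(2k+3)(n+2).
\]
Applying Lemma \ref{atoroidal} one curve at a time shows that $Y'$ is irreducible and atoroidal.

By Lemma \ref{curves}(1), choose an essential curve $c\subset\partial Y'$ at distance at least 3 from every compressing curve of $Y'$. It is not null-homotopic in $Y'$, by Dehn's lemma. Put $Y_n=Y'[c]$. This manifold is irreducible and atoroidal by Lemma \ref{atoroidal}, and boundary-irreducible by Lemmas \ref{annulussum} and \ref{V}(4). By Lemma \ref{undo}, it is the exterior of a handlebody $H\subset S^3$ of genus at least 2, and
\[
r(Y_n)\le(2k+2)(n+2)+2,\qquad g(Y_n)\ge(2k+3)(n+2).
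\]
This gives (3) with $C_0=6k+8$. Finally, an orientable $I$-bundle over a closed surface with connected boundary contains a closed nonorientable surface, so it does not embed in $S^3$.
\end{proof}

\section{Proof of Main Theorem}\label{proofmain}

The manifolds $Y_n$ contain essential annuli. These do no harm once a simple manifold is glued to the boundary.

\begin{lemma}\label{union}
Let $Y$ be irreducible, boundary-irreducible and atoroidal, with connected boundary $F$ of genus at least 2. Let $E$ be obtained by gluing $F$ to a boundary component of a simple manifold $X$. Then $E$ is simple.
\end{lemma}

\begin{proof}
The surface $F$ is incompressible in $E$ and both sides are irreducible. So $E$ is irreducible, and any compressing disk for $\partial E$ can be isotoped into $X$. Hence $E$ is boundary-irreducible.

Let $S$ be a properly embedded incompressible annulus or torus in $E$, isotoped to meet $F$ in as few curves as possible. These curves are essential in both surfaces. If there are any, then some component of $S\cap X$ is an incompressible annulus with a boundary curve on $F$. Since $X$ is simple, this annulus is parallel into $F$, and pushing it across $F$ reduces the intersection. So $S$ misses $F$.

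Now $Y$ is atoroidal and disjoint from $\partial E$, so $S$ lies in $X$ and is parallel into $\partial X$. It is not parallel into $F$, because $F$ is not a torus and does not meet $\partial S$. Thus $S$ is boundary-parallel in $E$.
\end{proof}

\begin{lemma}\label{relativerank}
In the situation of Lemma \ref{union}, let $f$ be the genus of $F$, and let $b$ be the sum of the genera of the components of $\partial E$. Then
\[
r(E)\le r(Y)+g(X)-f+b .
\]
\end{lemma}

\begin{proof}
Take a minimal genus splitting of $X$, and let $Z$ be the compression body that contains $F$. Let $G_1,\dots,G_s$ be the other components of $\partial X$ in $Z$, and let $b'\le b$ be the sum of their genera. Then $\pi_1(Z)$ is the free product of $\pi_1(F)$, the groups $\pi_1(G_i)$, and a free group of rank $g(X)-f-b'$. It maps onto $\pi_1(X)$. So $\pi_1(X)$ is generated by $\pi_1(F)$ and
\[
2b'+(g(X)-f-b')\le g(X)-f+b
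\]
further elements. Together with $\pi_1(Y)$, these elements generate $\pi_1(E)$.
\end{proof}

We can now assemble the pieces.

\begin{mainagain}
Let $M$ be a compact connected orientable 3-manifold with no spherical boundary components, and let $h,n\ge 1$. Then the interior of $M$ contains a genus $h$ handlebody whose exterior $E$ is tg-hyperbolic and satisfies $g(E)\ge r(E)+n$.
\end{mainagain}

\begin{proof}
Let $b$ be $h$ plus the sum of the genera of the components of $\partial M$. Take the decomposition $S^3=Y\cup_FH$ of Proposition \ref{Yn} with $Y=Y_{n+b}$, and let $f$ be the genus of $F$. Forming the connected sum with $M$ along a ball in the interior of $H$, we write
\[
M=Y\cup_FW,\qquad W=H\# M .
\]
By Theorem \ref{existence}, the interior of $W$ contains a genus $h$ handlebody $J$ whose exterior $X$ in $W$ is simple. Since $X$ has no essential annuli, it is not an $I$-bundle over a closed surface.

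Let $\Psi:H\to H$ and $\psi:F\to F$ be as in Lemma \ref{curves}(2). After an isotopy supported in the interior of $H$, we may assume $\Psi$ is the identity on the ball used for the connected sum. It then defines a homeomorphism of $W$, which we also call $\Psi$. The exterior in $M$ of the handlebody $\Psi^m(J)$ is
\[
E_m=Y\cup_F\Psi^m(X)\cong Y\cup_{\psi^m}X .
\]
By Lemma \ref{union} and Theorem \ref{thurston}, every $E_m$ is tg-hyperbolic.

The manifolds $Y$ and $X$ do not depend on $m$. So for large $m$, Theorem \ref{li} gives $g(E_m)=g(Y)+g(X)-f$. Comparing with Lemma \ref{relativerank}, we obtain
\[
g(E_m)-r(E_m)\ge g(Y)-r(Y)-b\ge n. \qedhere
\]
\end{proof}

\section{Linear bounds}\label{bounds}

The proof above gives no upper bound on the rank, because we did not control $g(X)$. For knots in $S^3$ we can instead use a curve on $\partial Y_n$, which costs only one extra generator.

Fix $n$, and let $S^3=Y\cup_FH$ be as in Proposition \ref{Yn}, with $Y=Y_n$. Let $f$ be the genus of $F$. By Lemma \ref{curves}, choose a nonseparating curve $\gamma_0\subset F$ at distance at least 3 from every compressing curve of $H$, and choose $\Psi$ and $\psi$ as in part (2) of that lemma. Put $\gamma_m=\psi^m(\gamma_0)$. Since $\psi$ permutes the compressing curves of $H$, each $\gamma_m$ also has distance at least 3 from all of them.

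Let $K_m$ be the curve $\gamma_m$ regarded as a knot in $S^3$. Let $P_m$ be the complement in $F$ of an open annular neighborhood of $\gamma_m$. Then $E(K_m)$ is homeomorphic to the manifold obtained by gluing $Y$ to $H$ along $P_m$ only.

\begin{lemma}\label{knothyp}
For large $m$, the knot $K_m$ is hyperbolic.
\end{lemma}

\begin{proof}
We first show that, for large $m$ and for $N$ equal to $H$ or $Y$:
\begin{enumerate}
\item[(a)] every compressing curve of $N$ meets $\gamma_m$ at least three times;
\item[(b)] no essential annulus in $N$ has boundary disjoint from $\gamma_m$.
\end{enumerate}

For $H$, statement (a) follows from the distance bound. An essential annulus in a handlebody is boundary-compressible, and boundary-compressing it gives a compressing disk disjoint from it. If its boundary missed $\gamma_m$, then $\gamma_m$ would be within distance 2 of a compressing curve. This proves (b).

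For $Y$, statement (a) is vacuous. Every essential annulus in $Y$ can be isotoped into the characteristic submanifold \cite{JS,Johannson}. This submanifold meets $F$ in an incompressible subsurface, which is not all of $F$ because $Y$ is not an $I$-bundle over a closed surface and $F$ is not a torus. So there is an essential curve $\delta\subset F$ within distance 1 of the boundary curves of every essential annulus. Thus (b) holds once $d(\delta,\gamma_m)\ge3$.

We now check that $(N,P_m)$ has Property C$'$ in both cases. The manifold $N$ is irreducible, and by (a) both $P_m$ and the complementary annulus are incompressible. The surface $P_m$ is connected and has negative Euler characteristic. If a disk meets $P_m$ in one or two arcs, then its boundary meets $\gamma_m$ at most twice, so the disk is boundary-parallel by (a) and irreducibility. If an incompressible annulus misses $\partial P_m$, then its boundary can be isotoped off $\gamma_m$, so the annulus is boundary-parallel by (b). Finally, $N$ is atoroidal, so it contains no incompressible torus. By Lemma \ref{gluing}, $E(K_m)$ is simple, and Theorem \ref{thurston} applies.
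\end{proof}

\begin{lemma}\label{knotgenus}
For large $m$, we have $g(E(K_m))\ge g(Y)+1$.
\end{lemma}

\begin{proof}
Let $Z_0$ be a solid torus neighborhood of $\gamma_0$ in $H$, cut off by a boundary-parallel annulus $A$. Perform Dehn surgery on the core of $Z_0$ along a slope that meets the core curve of $A$ twice. This turns $Z_0$ into a solid torus $Z$ around which $A$ winds twice. It turns $H$ into a manifold $X$ with $\partial X=F$, which is an annulus sum of a copy of $H$ with $Z$, along $\gamma_0$ and the core curve of $A$. By Lemma \ref{annulussum}, $X$ is irreducible and boundary-irreducible. In particular $X$ is not a handlebody, so $g(X)\ge f+1$.

We claim $X$ is not an $I$-bundle over a closed surface. The annulus $A$ is essential in $X$, since $\pi_1(A)$ injects into the fundamental group of each side and surjects onto neither. If $X$ were such an $I$-bundle, then $A$ could be made vertical, and $H$ would be an $I$-bundle whose vertical boundary is a neighborhood of $\gamma_0$. The vertical disk over an essential arc of the base would give a compressing curve of $H$ meeting $\gamma_0$ at most twice. This contradicts the choice of $\gamma_0$.

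The homeomorphism $\Psi^m$ carries the core of $Z_0$ to a knot isotopic to $K_m$. Hence $Y\cup_{\psi^m}X$ is a Dehn filling of $E(K_m)$. For large $m$, Lemma \ref{genusfacts}(1) and Theorem \ref{li} give
\[
g(E(K_m))\ge g(Y\cup_{\psi^m}X)=g(Y)+g(X)-f\ge g(Y)+1. \qedhere
\]
\end{proof}

\begin{linearagain}
There is a constant $C$ such that for every $n\ge1$ there is a hyperbolic knot $K\subset S^3$ with $r(E(K))\le Cn$ and $g(E(K))\ge r(E(K))+n$.
\end{linearagain}

\begin{proof}
Take $K=K_m$, with $m$ large enough for Lemmas \ref{knothyp} and \ref{knotgenus}. Since $P_m$ is connected, $\pi_1(E(K))$ is generated by the images of $\pi_1(Y)$ and $\pi_1(H)$. The group $\pi_1(F)$ maps onto $\pi_1(H)$, and it is generated by $\pi_1(P_m)$ and one more element, because $\gamma_m$ is nonseparating. As $P_m\subset Y$, it follows that $r(E(K))\le r(Y)+1$. By Proposition \ref{Yn}, $r(E(K))\le(C_0+1)n$ and
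\[
g(E(K))-r(E(K))\ge g(Y)-r(Y)\ge n. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
Choose a hyperbolic knot $K\subset S^3$ with $g(E(K))\ge r(E(K))+n+1$. All but finitely many Dehn fillings of $E(K)$ are hyperbolic \cite{Thurston}, and all but finitely many have Heegaard genus at least $g(E(K))-1$ \cite{MR,Rieck}. Filling does not increase the rank. So we may take $\Sigma$ to be the result of $1/q$ surgery on $K$ for any large $q$.
\end{proof}

Note that the knots in Theorem \ref{linear} satisfy $g(E(K))\ge(1+1/C)\,r(E(K))$. The constant $C$ depends only on the number of curves in one 2-generated diagram of $B$, and we have not tried to minimize it. The construction does not decide whether every knot with a two-generator group has tunnel number one.

\end{document}
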